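# The Ricci flow on Fano manifolds with arbitrary markings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kähler-Ricci flow on a Fano manifold marked by an arbitrary klt closed positive current in a nef class. Along any sequence of times tending to infinity, the flow subconverges in the Gromov-Hausdorff topology to a twisted shrinking soliton on a normal projective variety. This is the Hamilton-Tian conjecture for the twisted flow. The Duistermaat-Heckman measure of the soliton depends neither on the sequence nor on the initial metric. The limiting space can depend on the sequence: for a suitable marking of $\mathbb P^2$, the flow accumulates at both $\mathbb P^2$ and $\mathbb P(1,1,4)$.

## 1. Introduction

A Fano manifold need not carry a Kähler-Einstein metric, and the Kähler-Ricci flow is the natural way of finding a substitute. Two things are asked of the flow. The first is that, along sequences of times, it should approach a shrinking soliton on a possibly singular variety. This is the Hamilton-Tian conjecture, proved by Tian-Zhang [TZ] in dimension three and by Chen-Wang [CW] and Bamler [Ba] in general (see also [WZ]). The second is that the limit should be unique. This was proved by Chen-Sun-Wang [CSW] and Han-Li [HL].

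The same two questions arise when the manifold is marked, that is, when part of the Ricci curvature is prescribed by a positive current $\theta$. For the sphere with marked points, Phong, Song, Sturm and Wang [P1, P2] answered both affirmatively. In higher dimensions the following is known.

- For smooth $\theta$, Collins-Székelyhidi [CS] proved Perelman's estimates, and convergence when a twisted Kähler-Einstein metric exists. K. Zhang [Z] proved the partial $C^0$ estimate, and noted that Hamilton-Tian compactness seemed out of reach.
- For a smooth anticanonical divisor, Liu-Zhang [LZ] proved Perelman's estimates, and convergence when a conical Kähler-Einstein metric exists.
- For an arbitrary klt current, Berman-Boucksom-Jonsson [BBJ] related the existence of twisted Kähler-Einstein currents to stability.

We answer both questions for general currents. The first answer is yes, and the second is no.

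Let $X$ be a projective manifold of dimension $n\ge2$ and $L$ an ample line bundle. Let $\omega_L\in2\pi c_1(L)$ be a Kähler form, $V=\int\omega_L^n$, and $\lambda>0$.

**Definition 1.1.** A *marking* is a closed positive current $\theta\in2\pi(c_1(X)-\lambda c_1(L))$ whose class is nef, and such that $e^{-\psi}$ is locally integrable whenever $\theta=i\partial\bar\partial\psi$ locally.

We consider the flow
$$\partial_t\omega=-Ric(\omega)+\lambda\omega+\theta,\qquad \omega(0)=\omega_L+i\partial\bar\partial\varphi_0,\tag{1.1}$$
with $\varphi_0$ continuous and $\omega_L$-psh. Its construction is recalled in §2. For $\theta=2\pi[D]$ it is the conical flow.

Since $\theta$ may be singular on a dense set, $\omega(t)$ need not be smooth anywhere. For a positive current $\omega$ with continuous potentials on a normal variety $Y$, we therefore use the intrinsic distance
$$d_\omega(x,y)=\sup\{g(x)-g(y):\ g\in C^0(Y)\cap W^{1,2}_{loc}(Y_{reg}),\ i\partial g\wedge\bar\partial g\le\omega\}.$$
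For a Kähler metric this is a fixed multiple of the Riemannian distance.

**Definition 1.2.** A *twisted soliton* consists of such a pair $(Y,\omega)$, a closed positive current $\theta_Y$ on $Y_{reg}$, a holomorphic vector field $\zeta$ and a real function $u\in C^0(Y)$, such that on $Y_{reg}$
$$Ric(\omega)+i\partial\bar\partial u=\lambda\omega+\theta_Y,\qquad \iota_\zeta\omega=i\bar\partial u,\qquad \iota_\zeta\theta_Y=0 .\tag{1.2}$$
The first equation means that $\omega^n=e^{u-\lambda\phi-\psi}dV$ in local coordinates, for suitable potentials $\phi,\psi$ of $\omega,\theta_Y$. We normalize $\int e^{-u}\omega^n=V$, and call $u_*(\omega^n/V)$ the Duistermaat-Heckman measure.

The flow of ${\rm Re}\,\zeta$ preserves $\theta_Y$ and turns $\omega$ into a self-similar solution of (1.1).

**Theorem 1.1.** *Let $\theta$ be any marking, and $\omega(t)$ any solution of (1.1).*

1. *Every sequence $t_j\to\infty$ has a subsequence with the following property. There are embeddings $\Phi_j:X\to\mathbb P^N$ by a fixed power of $L$ whose images converge to a normal variety $Y$. On $Y_{reg}$, the currents $\omega(t_j)$ and $\theta$ converge to the currents $\omega_\infty$ and $\theta_\infty$ of a twisted soliton on $Y$.*
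2. *The distance $d_{\omega_\infty}$ induces the topology of $Y$, and $(X,d_{\omega(t_j)})\to(Y,d_{\omega_\infty})$ in the Gromov-Hausdorff topology.*
3. *The Duistermaat-Heckman measure of the soliton is independent of the sequence and of the initial metric.*

For semi-stable divisors, the limit can be identified as on the sphere.

**Theorem 1.2.** *Let $\theta=2\pi[D]$ be a marking, where $D$ is a $\mathbb Q$-divisor and $(X,D)$ is K-semistable. Then the flow converges in the Gromov-Hausdorff topology to the Kähler-Einstein metric on the K-polystable degeneration of $(X,D)$. The convergence is uniform for $\varphi_0$ in bounded subsets of $C^0(X)$.*

In general, however, even the topology of the limit is not determined. Consider the following two quotients of the Fubini-Study metric with $Ric=\frac32\omega$, both by diagonal groups of order four:
$$Y_1=\mathbb P^2/(\mathbb Z_2\times\mathbb Z_2)\cong\mathbb P^2,\qquad Y_2=\mathbb P^2/\mathbb Z_4\cong\mathbb P(1,1,4).$$
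Here $\mathbb Z_4$ acts on the last coordinate. The space $Y_2$ is not a topological manifold.

**Theorem 1.3.** *Let $X=\mathbb P^2$, $L=\mathcal O(1)$ and $\lambda=\frac32$. There are a marking $\theta$ and times $t_j\to\infty$ such that, for every smooth initial Kähler metric,*
$$(X,d_{\omega(t_{2j+1})})\to Y_1,\qquad (X,d_{\omega(t_{2j})})\to Y_2$$
*in the Gromov-Hausdorff topology. In each dimension $n>2$ the same occurs on $\mathbb P^2\times\mathbb P^{n-2}$, with limits $Y_a\times\mathbb P^{n-2}$.*

The marking in Theorem 1.3 is a limit of divisors, and we claim no regularity for it. We do not address uniqueness of the limit for smooth markings or for unstable divisors.

The proof of Theorem 1.1 uses no $\epsilon$-regularity theorem for the flow. Instead we compare $\omega(t)$, at every scale, with a metric whose Ricci curvature is bounded below at that scale, and apply the theory of Liu-Székelyhidi [LS]. The comparison metric is one step of Rubinstein's Ricci iteration [R]. A comparison of this kind at a single scale was used in [Z, WZ].

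Theorem 1.3 is inspired by Kiselman's positive currents with non-unique tangents [Ki]. Related phenomena for Ricci limit spaces were found by Colding-Naber [CN], and by Karmakar [Ka], whose Kähler example has non-isometric tangent cones on one and the same variety.

In §2 we construct the flow and prove Perelman's estimates uniformly in the marking. In §3 we prove the compactness of the time slices, and in §4 we complete the proof of Theorem 1.1. Theorems 1.2 and 1.3 are proved in §5 and §6.

## 2. The flow and Perelman's estimates

We write $|\nabla v|^2=g^{i\bar j}v_iv_{\bar j}$, $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $\Box=\partial_t-\Delta$ and $\omega_\varphi=\omega_L+i\partial\bar\partial\varphi$. Let $\Omega=f\omega_L^n$ satisfy $Ric(\Omega)=\lambda\omega_L+\theta$. Then (1.1) becomes
$$\dot\varphi=\log\frac{\omega_\varphi^n}{\Omega}+\lambda\varphi.\tag{2.1}$$
By the openness theorem [GZ], there are $p>1$ and $A$ such that
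$$A^{-1}\le\lambda\le A,\qquad Ric(\Omega)\ge\lambda\omega_L,\qquad f\ge A^{-1},\qquad \|f\|_{L^p}\le A,\qquad|\varphi_0|\le A.\tag{2.2}$$
Constants $c,C>0$ will depend only on $X,\omega_L,p,A$.

### 2.1 Construction of the flow

Assume first that $f$ and $\varphi_0$ are smooth and $\omega_{\varphi_0}>0$. Then (2.1) has a smooth solution for all time. The next two lemmas are of a standard type, cf. [GLZ].

**Lemma 2.1.** *For $0<t\le T$ we have $|\varphi|\le C_T$ and $n\log t-C_T\le\dot\varphi\le C_T/t$.*

*Proof.* Solve $\omega_\chi^n={\rm const}\cdot\Omega$, with $|\chi|\le C$ by [Ko]. The maximum principle bounds $w=\varphi-\chi$. We have $\Box\dot w=\lambda\dot w$ and $\Box w=\dot w-n+{\rm tr}_\omega\omega_\chi$. Hence
$$\Box\big(\lambda^{-1}(1-e^{-\lambda t})\dot w-w-nt\big)\le0,$$
which gives the upper bound for $\dot\varphi$.

Next, ${\rm tr}_\omega\omega_\chi\ge C_T^{-1}e^{-\dot w/n}$. At a minimum of $\dot w+w-n\log t$ we thus have $C_T^{-1}e^{-\dot w/n}+(\lambda+1)\dot w\le n+n/t$. So $e^{-\dot w/n}\le C_T/t$ there, and the lower bound follows. ∎

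**Lemma 2.2.** *Let $(\lambda,f)$ and $(\lambda',f')$ satisfy (2.2), with the same $\varphi_0$, and assume $\omega_{\varphi_0}\le A\omega_L$. Put $\kappa=\|f-f'\|_{L^p}+|\lambda-\lambda'|$. Then $|\varphi-\varphi'|\le C_T\kappa^{1/(n+1)}$ on $[0,T]$.*

*Proof.* We may assume that $\epsilon=\kappa^{1/(n+1)}$ is small and positive. Since $\dot\varphi\le C$ at $t=0$, we have $\dot\varphi\le C_T$. By [Ko] there is a smooth $\rho$ with $|\rho|\le C$ and $\omega_\rho^n\ge c\kappa^{-1}|f-f'|\omega_L^n$. Then $\tilde\varphi=(1-\epsilon)\varphi+\epsilon\rho-\epsilon b(t)$ satisfies
$$\omega_{\tilde\varphi}^n\ge\big((1-\epsilon)^ne^{\dot\varphi-\lambda\varphi}f+c\epsilon^{-1}|f-f'|\big)\omega_L^n\ge(1-\epsilon)^ne^{\dot\varphi-\lambda\varphi}f'\omega_L^n .$$
Choose $b(0)=C'$ and $b'=\lambda'b+C'-n\log t$, with $C'$ large. By Lemma 2.1, $\tilde\varphi$ is a subsolution of the equation for $\varphi'$, and $\tilde\varphi(0)\le\varphi_0$. Thus $\tilde\varphi\le\varphi'$. Now exchange the two solutions. ∎

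Let $\theta$ be a general marking. Its class becomes Kähler when $\lambda$ is decreased. By [BK] there are therefore smooth data $(\lambda_i,f_i)$, satisfying (2.2) for a larger $A$, with $\lambda_i\to\lambda$ and $f_i\to f$ in $L^p$. We also approximate $\varphi_0$ uniformly by Kähler potentials.

By Lemma 2.2 and the maximum principle, the smooth flows converge uniformly on bounded time intervals, and the limit is independent of all choices. This limit is the solution of (1.1). Lemma 2.2 remains valid for it.

### 2.2 Perelman's estimates

We return to smooth data. Let $u=\dot\varphi+c(t)$ be normalized so that $d\mu=V^{-1}e^{-u}\omega^n$ is a probability measure, and set $H=-\int u\,d\mu\ge0$. Then
$$Ric(\omega)+i\partial\bar\partial u=\lambda\omega+\theta,\qquad \Box u=\lambda(u+H),\qquad\partial_t\log d\mu=-\lambda(u+H),\tag{2.3}$$
$$\Box\Delta u=\lambda\Delta u-|\nabla\bar\nabla u|^2,\qquad \Box|\nabla u|^2\le\lambda|\nabla u|^2-|\nabla\nabla u|^2-|\nabla\bar\nabla u|^2.\tag{2.4}$$
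Let $\mathcal L$ be the self-adjoint operator on $L^2(\mu)$ with $\langle\mathcal Lv,v\rangle=\int|\bar\partial v|^2d\mu$. Since $\theta\ge0$, the Bochner formula gives
$$\int|\bar\nabla\bar\nabla v|^2d\mu\le\langle\mathcal L(\mathcal L-\lambda)v,v\rangle .\tag{2.5}$$
So the nonzero eigenvalues of $\mathcal L$ are at least $\lambda$, and
$$-\dot H=Q:=\int\big(|\nabla u|^2-\lambda(u+H)^2\big)d\mu\ge0.\tag{2.6}$$

The following lemma adapts Perelman's argument [ST, CS, LZ]. We give the proof because the constants must depend only on (2.2).

**Lemma 2.3.** *For $t\ge2$ we have $|u|+|\nabla u|+|\Delta u|\le C$, and*
$$\|v\|^2_{L^{2n/(n-1)}(\omega^n)}\le C\int(|\nabla v|^2+v^2)\,\omega^n\quad\text{for all }v.\tag{2.7}$$

*Proof.* *Lower bound.* For $t\ge\frac12$ we have $\Delta u\le C$ by (2.4), and $H\le C$ by Lemma 2.1 and (2.6). Hence $\dot u\le\lambda u+C_1$. If $\lambda u+C_1$ were negative at some point, $u$ would tend to $-\infty$ on an open set. By (2.3) the $\mu$-measure of this set would tend to infinity, which is absurd. So $\hat u=u+B\ge1$ for a uniform constant $B$.

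*Gradient.* At a spatial maximum of $G=|\nabla u|^2/\hat u$ we have $\nabla|\nabla u|^2=G\nabla u$. Thus $G\le|\nabla\nabla u|+|\nabla\bar\nabla u|$, and (2.3) and (2.4) give
$$\Box G\le\hat u^{-1}G\,(\lambda B-G/2).$$
As $\hat u$ is bounded on $[\frac12,1]$, it follows that $G\le C$ for $t\ge1$.

*Entropy.* Put $S=R-{\rm tr}_\omega\theta=n\lambda-\Delta u$. The twisted entropy
$$\inf_{\int v^2\omega^n=1}\int\big(\tau(4|\nabla v|^2+Sv^2)-v^2\log v^2\big)\omega^n-n\log\tau$$
is nondecreasing along the flow when $\dot\tau=\lambda\tau-1$ [CS]. If $t\ge2$ and $\tau(t)\in(0,1]$, then $\tau(1)$ lies in a fixed compact subset of $(0,\infty)$.

At time $1$ we have $S\ge-C$, and $\omega^n/\omega_L^n$ is bounded below and bounded in $L^p$. By [GPSS, Theorem 2.1], $\omega(1)$ then satisfies a uniform Sobolev inequality with some exponent greater than $2$. By Jensen's inequality, the entropy at time $1$ is bounded below. Therefore, for $t\ge2$, $0<\tau\le1$ and $\int v^2\omega^n=1$,
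$$\int v^2\log v^2\,\omega^n\le\tau\int(4|\nabla v|^2+Sv^2)\,\omega^n-n\log\tau+C.\tag{2.8}$$

*Upper bound.* Let $y=\log\hat u$, so that $|\nabla y|+|\nabla u||\nabla y|\le C$. For $v=g(y)$, integration by parts gives
$$\int(4|\nabla v|^2+Sv^2)\omega^n\le C\int(g^2+g'^2)(y)\,\omega^n.$$
Fix a value $y_0$ of $y$, and let $m(r)$ be the volume of $\{|y-y_0|<r\}$. Since $\liminf_{r\to0}r^{-2n}m(r)>0$, there is a first $j\ge0$ such that $r=2^{-j}$ satisfies $m(r/2)\ge3^{-2n}m(r)$. For this $r$ we have $m(r)\le r^{2n}m(1)$.

Apply (2.8) with $\tau=r^2$ to the normalization of a cut-off $g(y)$ which equals $1$ for $|y-y_0|\le r/2$ and vanishes for $|y-y_0|\ge r$. By Jensen's inequality, $-\log m(r)\le C-2n\log r$. Hence $m(1)\ge c$ for every $y_0$. The range of $y$ is an interval which meets $[0,\log B]$, and the total volume is $V$. So $y\le C$.

With Lemma 2.1, this bounds $u$ and $\nabla u$ for $t\ge1$. The inequality
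$$\Box(2|\nabla u|^2-\Delta u)\le-(\Delta u)^2/n-\lambda\Delta u+C$$
then bounds $-\Delta u$ for $t\ge2$. Now $S$ is bounded, and (2.8) implies (2.7) by [BCLS]. ∎

## 3. Compactness of the time slices

In this section a *slice* is a metric $\omega=\omega(t)$, $t\ge3$, of a smooth flow satisfying (2.2). Let $h$ be a metric on $L$ with curvature $\omega$. Let $\{s_a\}$ be an orthonormal basis of $H^0(X,L^k)$ for $\int|s|^2_{h^k}\omega^n$, and put $b_k=\sum|s_a|^2_{h^k}$.

We use two results on polarized Kähler manifolds $(M,L,\eta)$ with $Ric(\eta)>-\eta$ whose unit balls have volume at least $c$. These manifolds satisfy a uniform Sobolev inequality.

**(A)** ([LS], in the form [Z, §1.2].) There is a uniform $m$ such that the Bergman function of $L^m$ is bounded above and below by uniform positive constants.

**(B)** ([LS, Theorem 1.1], following [DS].) If the diameters are also bounded, there is a uniform multiple $k_0$ of $m$ for which orthonormal bases of $H^0(L^{k_0})$ define embeddings. Along a subsequence of any sequence, the images converge as cycles to a normal variety $Y$, and the embeddings converge to a homeomorphism from the Gromov-Hausdorff limit onto $Y$.

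### 3.1 Comparison metrics at every scale

For each integer $\ell\ge1$, the Aubin-Yau theorem provides a Kähler metric
$$\eta_\ell=\omega+i\partial\bar\partial w_\ell,\qquad\eta_\ell^n=e^{\ell w_\ell-u}\omega^n.$$

**Lemma 3.1.** *We have $|\ell w_\ell|\le C$ and $Ric(\eta_\ell)>-\ell\eta_\ell$. All unit balls of $\ell\eta_\ell$ have volume at least $c$. The constants are independent of $\ell$.*

*Proof.* The maximum principle gives $\inf u\le\ell w_\ell\le\sup u$. By (2.3), $Ric(\eta_\ell)=(\lambda+\ell)\omega+\theta-\ell\eta_\ell$.

Now rescale, and write $\omega,\eta,w$ for $\ell\omega,\ell\eta_\ell,\ell w_\ell$. Then $w$ is bounded, $\eta^n$ and $\omega^n$ are comparable, and (2.7) still holds. Let $T=\eta^a\wedge\omega^{n-1-a}$, and let $\chi$ be a Lipschitz function. We have $i\partial\bar\partial e^w=e^w(\eta-\omega+i\partial w\wedge\bar\partial w)$, and likewise $i\partial\bar\partial e^{-w}=e^{-w}(\omega-\eta+i\partial w\wedge\bar\partial w)$. Multiply the latter by $\chi^2T$, integrate by parts, and use the Cauchy-Schwarz inequality. This gives
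$$\int\chi^2e^{-w}\,\omega\wedge T\le\int e^{-w}(\chi^2\eta+i\partial\chi\wedge\bar\partial\chi)\wedge T .$$
Let $B_r$ denote concentric $\eta$-balls. Apply this $n-1$ times with cut-offs between $B_2$ and $B_3$, and then use the Bishop-Gromov inequality:
$$\int_{B_2}\eta\wedge\omega^{n-1}\le C\int_{B_3}\eta^n\le C\int_{B_1}\eta^n .$$
If $v$ is the standard cut-off between $B_1$ and $B_2$, then $|\nabla v|^2_\omega\,\omega^n\le C\eta\wedge\omega^{n-1}$. So (2.7) yields ${\rm Vol}(B_1)^{1-1/n}\le C\,{\rm Vol}(B_1)$, and the lemma follows. ∎

Put $\eta=\eta_1$. Its volume is $V$, so its diameter is bounded and (B) applies. Let $\Phi:X\to\mathbb P^N$ be the embedding defined by the basis $\{s_a\}$ of $H^0(X,L^{k_0})$. It differs from the embedding defined by $\eta$ by a linear map which is bounded together with its inverse.

**Lemma 3.2.** *The following hold uniformly over all slices.*

1. *$ck^n\le b_k\le Ck^n$ for every multiple $k$ of $m$.*
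2. *$\omega\ge c\,\Phi^*\omega_{FS}$.*
3. *The functions $\log b_{k_0}$, $u$ and $d_\omega$ are equicontinuous with respect to $d_\eta$.*

*Proof.* (1) Apply (A) to $(X,L^\ell,\ell\eta_\ell)$. By Lemma 3.1, the Hermitian metrics on $L^{m\ell}$ defined by $\omega$ and $\eta_\ell$ are uniformly equivalent, and so are the volume forms. This argument needs only $t\ge2$.

(2) Let $\Phi'$ be the embedding at time $t-1$, and put $\beta=k_0^{-1}\Phi'^*\omega_{FS}$. By (1) and Lemma 2.3, on $[t-1,t]$ we can write $\omega(s)=\beta+i\partial\bar\partial w$ with $|w|\le C$ and $\dot w=u$. Since $\theta\ge0$, the parabolic Schwarz lemma gives $\Box\log{\rm tr}_\omega\beta\le C\,{\rm tr}_\omega\beta$. Also $\Box w=u-n+{\rm tr}_\omega\beta$.

The maximum principle for $(s-t+1)\log{\rm tr}_\omega\beta-C'w$, with $C'$ large, bounds ${\rm tr}_\omega\beta$ at time $t$. The $L^2$ norms at times $t-1$ and $t$ are uniformly equivalent, so (2) follows.

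(3) Sections of $L^k$ of unit norm have $\eta$-gradient at most $C(k)$, with respect to the metric $h^ke^{-kw_1}$ [DS, Proposition 2.1]. Hence $k^{-1}\log(b_ke^{-kw_1})$ is $C(k)$-Lipschitz for $d_\eta$. By (1), it differs from $-w_1$ by $O(k^{-1}\log k)$. So $w_1$ and $\log b_{k_0}$ are equicontinuous.

Suppose that $d_\omega(x,y)\ge\delta$. Let $k$ be a multiple of $m$ with $k\delta^2$ large, and choose $s$ of unit norm with $|s(x)|^2=b_k(x)$. Let $\chi$ be a cut-off between the $\omega$-balls of radii $\delta/3$ and $2\delta/3$ about $x$. Since $Ric(\omega)+i\partial\bar\partial u\ge0$ and $u$ is bounded, Hörmander's theorem solves
$$\bar\partial\sigma=s\,\bar\partial\chi,\qquad\|\sigma\|^2\le C/(k\delta^2).$$
The section $\sigma$ is holomorphic on the balls of radius $k^{-1/2}$ about $x$ and $y$. Moser iteration with (2.7) gives $|\sigma|^2\le Ck^n/(k\delta^2)$ at both points.

Put $s'=\chi s-\sigma$. By (1), the function $|s'|^2/b_k$ is at least $\frac12$ at $x$ and at most $\frac14$ at $y$. It is $C(k)$-Lipschitz for $d_\eta$, so $d_\eta(x,y)\ge c(\delta)$. Thus $d_\omega$ is equicontinuous, and so is $u$ because $|\nabla u|\le C$. ∎

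### 3.2 A smoothing lemma

Let $P_s=e^{s\Delta}$ be the heat semigroup of a fixed slice.

**Lemma 3.3.** *For $q\ge1$, $s=q^{-2}$ and any smooth real function $g$,*
$$\sup|\nabla P_sg|\le(Cq^{2n})^{1/2q}+Cq^n\,\|(|\nabla g|-1)_+\|_{L^2(\omega^n)} .$$

*Proof.* Let $\alpha$ be a $(0,1)$-form evolving by the Hodge heat equation, and put $e=|\alpha|^2$. Since $Ric\ge-i\partial\bar\partial u$,
$$(\partial_s-\Delta)e\le-|D\alpha|^2+u_{i\bar j}\,\alpha_{\bar i}\,\overline{\alpha_{\bar j}},$$
where $D$ is the full covariant derivative. Multiply by $re^{r-1}$, $r\ge1$, and integrate the last term by parts, so that only $\nabla u$ appears. Using $|\nabla u|\le C$ and Kato's inequality, we get
$$\frac d{ds}\int e^r\le-c\int|\nabla e^{r/2}|^2+Cr^2\int e^r .$$
Moser iteration with (2.7), started at the exponent $r\in[1,q]$, now gives $\sup e(s)^r\le Cq^{2n}\int e(0)^r$ at $s=q^{-2}$.

Write $\bar\partial g=\alpha_1+\alpha_2$, with $|\alpha_1|\le1$ and $|\alpha_2|=(|\nabla g|-1)_+$. Use $r=q$ for $\alpha_1$ and $r=1$ for $\alpha_2$. The Hodge heat flow is linear and commutes with $\bar\partial$, so the lemma follows. ∎

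### 3.3 Sequential limits

**Proposition 3.4.** *Let $\omega_j$ be slices, possibly of different flows, with $\lambda_j\to\lambda$. After passing to a subsequence, the following hold.*

1. *$X_j=\Phi_j(X)$ converges to a normal variety $Y$. The functions $u_j$ and the potentials of $\omega_j$ converge uniformly to a continuous function $u$ and to the continuous potentials of a current $\omega_\infty$ on $Y$.*
2. *On $Y_{reg}$, $\theta_j\to\theta_\infty$, the densities of $\mu_j$ converge in $L^1_{loc}$, and the first equation in (1.2) holds.*
3. *$d_{\omega_j}\to d_{\omega_\infty}$ uniformly, and $d_{\omega_\infty}$ induces the topology of $Y$.*

*Proof.* (1) We have $k_0\omega_j=\Phi_j^*\omega_{FS}-i\partial\bar\partial\log b_{k_0}$. So (1) follows from (B), Lemma 3.2 and the Arzelà-Ascoli theorem. In the same way, $d_{\omega_j}$ converges uniformly to a continuous pseudo-distance $d_\infty$ on $Y$. By Lemma 3.2(2), $d_\infty\ge c\,d_{FS}$. So $d_\infty$ is a distance inducing the topology of $Y$.

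Near a point of $Y_{reg}$, the $X_j$ are graphs over a coordinate ball, and they converge smoothly. We use these coordinates from now on. By Bedford-Taylor continuity, $\omega_j^n\to\omega_\infty^n$ on $Y_{reg}$. Both measures have mass $V$ and $\omega^n_\infty$ does not charge $Y_{sing}$, so the convergence holds on $\mathbb P^N$.

(2) Locally, write $\omega_j=i\partial\bar\partial\phi_j$ with $\phi_j\to\phi$ uniformly, and
$$d\mu_j=e^{-\lambda_j\phi_j-\psi_j}dV .$$
Then $i\partial\bar\partial\psi_j=\theta_j\ge0$. Lemma 3.2(2) gives $\psi_j\le C$, and the mass bound prevents $\psi_j\to-\infty$. Along a subsequence, $\psi_j\to\psi$ in $L^1_{loc}$, and $e^{-\psi}\in L^1_{loc}$ by Fatou's lemma. By the openness theorem and the Demailly-Kollár theorem [DK],
$$e^{-\psi_j}\to e^{-\psi}\ \text{ in }L^r_{loc}\ \text{ wherever }e^{-\psi}\in L^r_{loc}.\tag{3.1}$$
The case $r=1$ proves (2).

(3) The functions $g_j=d_{\omega_j}(x_j,\cdot)$ satisfy $i\partial g_j\wedge\bar\partial g_j\le\omega_j$. This inequality passes to the limit by weak lower semicontinuity. Hence $d_\infty\le d_{\omega_\infty}$. For the converse, let $g$ be admissible in the definition of $d_{\omega_\infty}$. We must show that $g$ is $1$-Lipschitz for $d_\infty$.

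Put $r=4n$, and let $U\subset Y_{reg}$ be the open set where $e^{-\psi}\in L^r_{loc}$. Its complement in $Y_{reg}$ is analytic, by the coherence of multiplier ideals. Since $\omega_j\ge c\,\omega_{FS}$, the coefficients of $\omega_j$ are at most $Ce^{-\psi_j}$. By (3.1), they converge weakly in $L^r_{loc}(U)$. In particular $\omega_\infty^n$ is the pointwise determinant on $U$, and $g\in W^{1,2r}_{loc}(U)$.

Moreover $\log\det\omega_j\to\log\det\omega_\infty$ in $L^1_{loc}$. Hence the nonnegative functions
$${\rm tr}_{\omega_\infty}\omega_j-n-\log(\omega_j^n/\omega_\infty^n)$$
tend to $0$ in $L^1_{loc}(U)$. It follows that $\omega_j\to\omega_\infty$ in measure on $U$.

Fix $\epsilon>0$. Since $\omega_\infty$ has bounded potentials, the usual $\log\log$ cut-offs, applied first to $Y_{sing}$ and then to $Y_{reg}\setminus U$, give $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and
$$\int\big((1-\chi)^2+|\nabla\chi|^2\big)\omega_\infty^n$$
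as small as we wish. Approximating $\chi g$ uniformly and in $W^{1,2r}$, we obtain $\tilde g\in C^\infty_c(U)$ with
$$\|\tilde g-g\|_{L^2(\omega_\infty^n)}+\|(|\nabla\tilde g|_{\omega_\infty}-1)_+\|_{L^2(\omega_\infty^n)}<\epsilon .$$
Extend $\tilde g$ smoothly to $\mathbb P^N$, with support near its support in $Y$, and let $\tilde g_j$ be its restriction to $X_j$. The functions $|\nabla\tilde g_j|_{\omega_j}$ are bounded and converge in measure. So $\|(|\nabla\tilde g_j|-1)_+\|_{L^2(\omega_j^n)}<\epsilon$ for large $j$.

Let $s=q^{-2}$. By Lemma 3.3, $P_s\tilde g_j$ has Lipschitz constant at most $(Cq^{2n})^{1/2q}+Cq^n\epsilon$. Also
$$\|P_s\tilde g_j-\tilde g_j\|_{L^2}\le\sqrt s\,\|\nabla\tilde g_j\|_{L^2}\le C/q.$$
Let $j\to\infty$, then $\epsilon\to0$, then $q\to\infty$. We find that $g$ is a limit in $L^2(\omega_\infty^n)$ of functions whose $d_\infty$-Lipschitz constants have upper limit at most $1$. As $g$ is continuous and $\omega_\infty^n$ has full support, $g$ is $1$-Lipschitz. ∎

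**Corollary 3.5.** *Proposition 3.4 holds for arbitrary flows satisfying (2.2), at times $t\ge3$. For fixed $t\ge3$, the distance $d_{\omega(t)}$ and the function $u(t)$ depend continuously on $(\lambda,f,\varphi_0)\in\mathbb R\times L^p\times C^0$, among data satisfying (2.2).*

*Proof.* Suppose that smooth data converge. By §2.1, the potentials at time $t$ converge uniformly on $X$. Then the $L^2$ inner products converge, and we can choose $\Phi_j$ converging to an embedding of $X$. So $Y=X$ in Proposition 3.4, and $d_{\omega_j}\to d_{\omega(t)}$ uniformly. The $u_j$ also converge uniformly, since their limit is determined by $\omega(t)^n=Ve^{u}\mu$, where $\mu$ is the normalization of $e^{-\lambda\varphi}\Omega$.

Both statements now follow by replacing each member of a sequence by a sufficiently close smooth approximation. ∎

## 4. Proof of Theorem 1.1

### 4.1 The soliton equation

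By (2.6) and Corollary 3.5, $H(t)$ decreases to a limit along the flow. Given $t_j\to\infty$, choose for each $j$ a smooth flow so close to ours on $[3,t_j]$ that the limits in Proposition 3.4 are unchanged and
$$\int_{t_j-1}^{t_j}Q_j\,dt\to0.$$
Differentiate (2.6), and use (2.3), (2.4) and the identity $\int\Delta|\nabla u|^2d\mu=\int|\nabla u|^2(|\nabla u|^2-\Delta u)d\mu$. Lemma 2.3 then gives $\dot Q\le C$. Hence $Q_j:=Q_j(t_j)\to0$.

It remains to construct $\zeta$. Put $\tilde u_j=u_j+H_j$, so that $Q_j=\langle(\mathcal L-\lambda_j)\tilde u_j,\tilde u_j\rangle$. Let $v_j$ be the projection of $\tilde u_j$ onto the eigenspaces of $\mathcal L$ with eigenvalue at most $2\lambda_j$. By the spectral theorem and (2.5),
$$\int\big(|\tilde u_j-v_j|^2+|\bar\partial(\tilde u_j-v_j)|^2+|\bar\nabla\bar\nabla v_j|^2\big)d\mu_j\le CQ_j\to0.\tag{4.1}$$
Let $\zeta_j$ and $\xi_j$ be the $(1,0)$-gradients of $u_j$ and $v_j$. By Lemmas 2.3 and 3.2(2), $\zeta_j$ is bounded in our local coordinates. Let $\zeta$ be a weak-$*$ limit on $Y_{reg}$.

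In these coordinates $\omega_j\ge c\,\omega_{Euc}$, so ${\rm tr}_{Euc}\,\omega_j\le C\det\omega_j$. Hence every $(0,1)$-form satisfies
$$\int|\alpha|_{Euc}\,dV\le C\int|\alpha|_{\omega_j}\omega_j^n.$$
The coordinate functions $z^a$ and the potentials $\phi_j$ have locally bounded $\omega_j$-energy, by the Chern-Levine-Nirenberg inequality. Moreover,
$$\bar\partial\big(\xi_j(z^a)\big)=(\bar\partial\xi_j)(z^a),\qquad\bar\partial\big(\xi_j(\phi_j)-v_j\big)=(\bar\partial\xi_j)(\phi_j).$$
By (4.1), both right-hand sides tend to $0$ in $L^1_{loc}$. So do $(\xi_j-\zeta_j)(z^a)$ and $(\xi_j-\zeta_j)(\phi_j)$.

Since $\partial\phi_j\to\partial\phi$ in $L^1_{loc}$, we conclude that $\zeta$ is holomorphic and that
$$\zeta(\phi)-\tilde u\ \text{ is holomorphic},\qquad\tilde u=\lim\tilde u_j.\tag{4.2}$$
Thus $\iota_\zeta\omega_\infty=i\bar\partial u$. The field $\zeta$ extends to $Y$ by normality.

Let $\chi$ be a test function in a coordinate ball. The form $\mathcal L-\lambda_j$ is nonnegative on functions of mean zero. The Cauchy-Schwarz inequality for this form gives
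$$\int\zeta_j(\chi)\,d\mu_j=\langle\mathcal L\tilde u_j,\bar\chi\rangle=\lambda_j\int\chi\,\tilde u_j\,d\mu_j+O(Q_j^{1/2}).$$
The densities of $\mu_j$ converge in $L^1$ to $\rho=e^{-\lambda\phi-\psi}$. In the limit we obtain
$$\zeta(\rho)=-({\rm div}\,\zeta+\lambda\tilde u)\rho .$$
Where $\zeta\neq0$, choose coordinates with $\zeta=\partial/\partial z^1$. Since $\rho$ is real, both of its real derivatives in $z^1$ are locally integrable. As $\rho\ge c$, the chain rule applies to $\log\rho$, and
$$\zeta(\lambda\phi+\psi)={\rm div}\,\zeta+\lambda\tilde u.$$
By (4.2), $\zeta(\psi)$ agrees almost everywhere with a holomorphic function. Therefore $\iota_\zeta\theta_\infty=0$. Together with Proposition 3.4, this proves parts 1 and 2.

### 4.2 The Duistermaat-Heckman measure

The idea of comparing the flow with geodesics comes from [DSz]. Assume first that the data are smooth. Add a function of time to $\varphi$ so that $\dot\varphi=u$, and put
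$$\Lambda(\varphi)=-\lambda^{-1}\log\int e^{-\lambda\varphi}\Omega .$$
Then $\dot\Lambda=-H$.

Let $v$ be the initial velocity of the weak geodesic which joins two Kähler potentials $\varphi,\varphi'$ in time $T$. Then $|v|\le\sup|\varphi-\varphi'|/T$. Let $\nu$ be the law of $v$ under $\omega_\varphi^n/V$. We use three facts.

- $T\int v\,d\mu_\varphi\le\Lambda(\varphi')-\Lambda(\varphi)$, because $\Lambda$ is convex along geodesics [B1].
- The law of the velocity is constant along the geodesic, and is the limit of the spectral measures of the associated Hermitian norms [B2]. By the min-max principle, changing $\varphi$ by at most $a$ changes $\nu$ by at most $a/T$ in the Wasserstein distance $W_1$.
- Geodesics minimize the action of the convex Lagrangian $V^{-1}\int e^{-\dot\varphi}\omega_\varphi^n$ [Le, Theorem 1.1]. This Lagrangian equals $1$ along the flow. So $\int e^{-x}d\nu\le1$ if $\varphi$ and $\varphi'$ lie on one flow line, a time $T$ apart.

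Now let $\varphi_t,\varphi'_t$ be two flows with the same marking, and let $H_\infty,H'_\infty$ be the limits of $H$ along them. Let $\nu'_T$ be the law for the geodesic from $\varphi'_3$ to $\varphi'_{3+T}$. Fix $t\ge3$, and let $v$ be the velocity of the geodesic from $\varphi_t$ to $\varphi'_{3+T}$ in time $T$.

As $T\to\infty$, we have $|v|\le C+o(1)$, and the law of $v$ is $o(1)$-close to $\nu_T'$. The three facts give, with $u=u(t)$,
$$c\int(u-v)^2d\mu_t\le\int(e^{u-v}-1-u+v)\,d\mu_t=\frac1V\int e^{-v}\omega_t^n-1+H(t)+\int v\,d\mu_t\le H(t)-H'_\infty+o(1).$$
Writing $\nu_t=u(t)_*(\omega_t^n/V)$, we obtain
$$c\,W_1(\nu_t,\nu'_T)^2\le H(t)-H'_\infty+o(1).\tag{4.3}$$

For a general marking, apply the same argument to smooth approximations, with $t$ and $T$ fixed. Let $\nu'_T$ be a limit point of the corresponding laws, chosen independently of $\varphi$ and $t$. Then (4.3) still holds.

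It follows that $H_\infty\ge H'_\infty$, and by symmetry the two are equal. By (4.3), $\nu_t$ is then Cauchy as $t\to\infty$, and its limit is the same for all flows. By Proposition 3.4(1), this limit is the Duistermaat-Heckman measure of every sequential limit. Theorem 1.1 is proved. ∎

## 5. The semi-stable case

We say that a log Fano pair *specializes* to another if the latter is the central fibre of a $\mathbb Q$-Gorenstein family over a smooth pointed curve which, off the central fibre, is a product with the former. We need the following results.

**(C)** If a pair specializes to a K-semistable pair, then it is K-semistable [BLX], and the two pairs have the same K-polystable degeneration, which is unique [LWX, BX].

**(D)** A log Fano pair with a Kähler-Einstein current is K-polystable [Be]. The current is unique up to automorphisms [BBEGZ].

*Proof of Theorem 1.2.* We first show that $H(t)\to0$, by the device used for the semi-stable sphere in [P1]. Let $E$ be the Monge-Ampère energy, normalized by $E(\varphi+1)=E(\varphi)+1$, and put $\mathcal F=\Lambda-E$. Along smooth flows, Jensen's inequality gives
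$$\dot{\mathcal F}=-H-V^{-1}\int u\,\omega^n\le-H.$$
By approximation, $(t-3)H(t)\le\mathcal F(\varphi_3)-\mathcal F(\varphi_t)$ along our flow.

Let $\gamma\in(0,\lambda)$ be rational. Since $(X,D)$ is K-semistable, the stability threshold of $\gamma L$ twisted by $\theta+(\lambda-\gamma)\omega_L$ is at least $\lambda/\gamma>1$. By [BBJ, Theorems A and B], there is a twisted Kähler-Einstein current, and it minimizes the corresponding Ding functional. Thus $\int e^{-\gamma(\varphi-E(\varphi))}\Omega\le C_\gamma$ for all bounded potentials $\varphi$. Consequently
$$\mathcal F(\varphi)\ge-C_\gamma-(1-\gamma/\lambda)\,{\rm osc}\,\varphi .$$
By Lemma 2.3, ${\rm osc}\,\varphi_t\le Ct$. Letting $t\to\infty$ and then $\gamma\to\lambda$, we get $H(t)\to0$, uniformly for bounded $\varphi_0$.

Take any $t_j\to\infty$ and any bounded sequence of initial potentials, and pass to a limit as in Corollary 3.5. The limiting function $u$ satisfies $\int e^{-u}\omega_\infty^n=V$ and $\int ue^{-u}\omega_\infty^n=0$, so $u=0$. We may assume that $\Phi_j(D)$ converges to a $\mathbb Q$-divisor $D_Y$. Then $\theta_\infty=2\pi[D_Y]$.

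The pair of cycles $(Y,D_Y)$ lies in the closure of a $PGL_{N+1}$-orbit. It is therefore the limit of a family $(\mathcal X,\mathcal D)\subset\mathbb P^N\times C$ over a smooth pointed curve, which after a base change is a product with $(X,D)$ off the central fibre. The central fibre is generically reduced with normal support. By Hironaka's lemma [Ha, III.9.12], it equals $Y$, and $\mathcal X$ is normal.

After shrinking $C$, the class $K_{\mathcal X}+\mathcal D+(\lambda/k_0)\mathcal O(1)$ is $\mathbb Q$-linearly equivalent to a multiple of $Y$. So the family is $\mathbb Q$-Gorenstein. The pair $(Y,D_Y)$ is klt, since its adapted measure is comparable to the finite measure $\omega_\infty^n$.

Thus $(X,D)$ specializes to a log Fano pair with Kähler-Einstein current $\omega_\infty$. By (C) and (D), this pair is the K-polystable degeneration of $(X,D)$, and the metric space $(Y,d_{\omega_\infty})$ is independent of the sequence. ∎

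## 6. Proof of Theorem 1.3

We construct divisors which are very close to one another as currents, but whose flows have different limits.

Give the coordinates $z=(x_0,x,y)$ on $\mathbb P^2$ the weights $(0,1,2)$. For a form $F$ of degree $d$ divisible by $6$, put
$$D_F=\frac3{2d}\{F=0\},\qquad\psi_F=\frac3{2d}\log\frac{|F|^2}{|z|^{2d}},\qquad f_F=e^{-\psi_F}.$$
When $D_F$ is klt, $2\pi[D_F]$ is a marking with density $f_F$, where $\omega_L=\omega_{FS}$. The two forms
$$P_1=(x_0xy)^{d/3},\qquad P_2=(x_0y-x^2)^{d/2}$$
both have weight exactly $d$. We say that $F$ has *type $a$* if $F=\epsilon P_a+G$, where $\epsilon\ne0$ and every monomial of $G$ has weight greater than $d$.

**Lemma 6.1.** *If $F$ has type $a$, then $(\mathbb P^2,D_F)$ is a K-semistable log Fano pair, and its flow converges to $Y_a$.*

*Proof.* As $s\to0$, the forms $s^{-d}F(x_0,sx,s^2y)$ converge to $\epsilon P_a$. So $(\mathbb P^2,D_F)$ specializes to $(\mathbb P^2,D_{P_a})$.

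The divisor $D_{P_1}=\frac12\{x_0xy=0\}$ is the branch divisor of the map which squares the coordinates. So this pair is Kähler-Einstein, and its metric space is $Y_1$.

The divisor $D_{P_2}$ is $\frac34$ times a smooth conic. Consider the family $\{x_0y-x^2=sw\}\subset\mathbb P(1,1,1,2)$ with the divisor $\frac34\{w=0\}$. It specializes $(\mathbb P^2,D_{P_2})$ to $(\mathbb P(1,1,4),\frac34\{w=0\})$. This is the quotient $\mathbb P^2/\mathbb Z_4$ with its branch divisor. So it is Kähler-Einstein, and its metric space is $Y_2$.

The lemma now follows from (C), (D) and Theorem 1.2. ∎

**Lemma 6.2.** *Let $F$ have type $1$ or $2$, with $f_F\in L^{3/2}$. For each $a\in\{1,2\}$ and $\delta>0$ there is a form $F'$ of type $a$ with $\|f_{F'}-f_F\|_{L^{3/2}}<\delta$.*

*Proof.* Let $F$ have degree $d$, and put $G=F^ky^6$. This form has degree $kd+6$, and all its monomials have weight at least $kd+12$. So $F'=\epsilon P_a+G$, with $P_a$ of degree $kd+6$, has type $a$ for every $\epsilon\neq0$.

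As $\epsilon\to0$, we have $\psi_{F'}\to\psi_G$ in $L^1$. As $k\to\infty$,
$$\psi_G=\frac{kd}{kd+6}\,\psi_F+\frac{9}{kd+6}\log\frac{|y|^2}{|z|^2}\longrightarrow\psi_F\quad\text{in }L^1 .$$
All these functions are $\frac32\omega_{FS}$-psh. So the lemma follows from the semicontinuity statement (3.1). ∎

We can now construct the marking. Let $a(j)=1$ for odd $j$ and $a(j)=2$ for even $j$. Start with $F_1=(x_0xy)^2$, which has type $1$ and satisfies $f_{F_1}\in L^{3/2}$.

Suppose that $F_j$ of type $a(j)$ has been chosen, and write $f_j=f_{F_j}$. By Lemma 6.1 and the uniformity in Theorem 1.2, there is a time $t_j\ge j+3$ such that the flow marked by $D_{F_j}$ satisfies
$$d_{GH}\big((X,d_{\omega(t_j)}),Y_{a(j)}\big)<1/j\qquad\text{whenever }\|\varphi_0\|_{C^2}\le j .$$

These initial potentials form a precompact subset of $C^0$. Markings whose densities are close to $f_j$ in $L^{3/2}$ satisfy (2.2) uniformly, by the compactness of quasi-psh functions. So Corollary 3.5 provides $\delta_j>0$ such that
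$$d_{GH}\big((X,d_{\omega(t_j)}),Y_{a(j)}\big)<2/j\qquad\text{whenever }\|\varphi_0\|_{C^2}\le j,\ \ \|f-f_j\|_{L^{3/2}}\le\delta_j .\tag{6.1}$$
We may assume that $\delta_j\le\delta_{j-1}/2$. By Lemma 6.2, choose $F_{j+1}$ of type $a(j+1)$ with $\|f_{j+1}-f_j\|_{L^{3/2}}\le\delta_j/2$, and continue.

The $f_j$ converge in $L^{3/2}$ to a function $f$, with $\|f-f_j\|_{L^{3/2}}\le\delta_j$ for every $j$. Taking $\delta_1$ small, we have $f\not\equiv0$. By compactness, $f=e^{-\psi}$ for a $\frac32\omega_{FS}$-psh function $\psi$. Hence
$$\theta=\tfrac32\omega_{FS}+i\partial\bar\partial\psi$$
is a marking. Every smooth initial potential satisfies $\|\varphi_0\|_{C^2}\le j$ for large $j$. So (6.1) proves the theorem for $\mathbb P^2$.

On $\mathbb P^2\times\mathbb P^{n-2}$, take $L=\mathcal O(3,2n-2)$ and $\lambda=\frac12$, and pull back the divisors from the first factor. Their class is nef, and Lemma 6.1 holds with $Y_a\times\mathbb P^{n-2}$ in place of $Y_a$. The rest of the argument is unchanged. ∎

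## References

[Ba] R. Bamler, Convergence of Ricci flows with bounded scalar curvature, Ann. of Math. 188 (2018).

[BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, Kähler-Einstein metrics and the Kähler-Ricci flow on log Fano varieties, J. reine angew. Math. 751 (2019).

[BBJ] R. Berman, S. Boucksom, M. Jonsson, A variational approach to the Yau-Tian-Donaldson conjecture, J. Amer. Math. Soc. 34 (2021).

[BCLS] D. Bakry, T. Coulhon, M. Ledoux, L. Saloff-Coste, Sobolev inequalities in disguise, Indiana Univ. Math. J. 44 (1995).

[Be] R. Berman, K-polystability of Q-Fano varieties admitting Kähler-Einstein metrics, Invent. Math. 203 (2016).

[B1] B. Berndtsson, A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry, Invent. Math. 200 (2015).

[B2] B. Berndtsson, Probability measures related to geodesics in the space of Kähler metrics, arXiv:0907.1806.

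[BK] Z. Błocki, S. Kołodziej, On regularization of plurisubharmonic functions on manifolds, Proc. Amer. Math. Soc. 135 (2007).

[BLX] H. Blum, Y. Liu, C. Xu, Openness of K-semistability for Fano varieties, Duke Math. J. 171 (2022).

[BX] H. Blum, C. Xu, Uniqueness of K-polystable degenerations of Fano varieties, Ann. of Math. 190 (2019).

[CN] T. Colding, A. Naber, Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications, arXiv:1108.3244.

[CS] T. Collins, G. Székelyhidi, The twisted Kähler-Ricci flow, arXiv:1207.5441.

[CSW] X. Chen, S. Sun, B. Wang, Kähler-Ricci flow, Kähler-Einstein metric, and K-stability, Geom. Topol. 22 (2018).

[CW] X. Chen, B. Wang, Space of Ricci flows (II), Part B, J. Differential Geom. 116 (2020).

[DK] J.-P. Demailly, J. Kollár, Semi-continuity of complex singularity exponents and Kähler-Einstein metrics on Fano orbifolds, Ann. Sci. ENS 34 (2001).

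[DS] S. Donaldson, S. Sun, Gromov-Hausdorff limits of Kähler manifolds and algebraic geometry, Acta Math. 213 (2014).

[DSz] R. Dervan, G. Székelyhidi, The Kähler-Ricci flow and optimal degenerations, J. Differential Geom. 116 (2020).

[GLZ] V. Guedj, C. H. Lu, A. Zeriahi, Stability of solutions to complex Monge-Ampère flows, Ann. Inst. Fourier 68 (2018).

[GPSS] B. Guo, D. H. Phong, J. Song, J. Sturm, Sobolev inequalities on Kähler spaces, arXiv:2311.00221.

[GZ] Q. Guan, X. Zhou, A proof of Demailly's strong openness conjecture, Ann. of Math. 182 (2015).

[Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[HL] J. Han, C. Li, Algebraic uniqueness of Kähler-Ricci flow limits and optimal degenerations of Fano varieties, Geom. Topol. 28 (2024).

[Ka] A. Karmakar, Donaldson-Sun theory in the conic case, arXiv:2608.18432.

[Ki] C. Kiselman, Tangents of plurisubharmonic functions, in *International Symposium in Memory of Hua Loo Keng*, Vol. II, Springer, 1991.

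[Ko] S. Kołodziej, The complex Monge-Ampère equation, Acta Math. 180 (1998).

[Le] L. Lempert, The principle of least action in the space of Kähler potentials, arXiv:2009.09949.

[LS] G. Liu, G. Székelyhidi, Gromov-Hausdorff limits of Kähler manifolds with Ricci curvature bounded below, arXiv:1804.08567.

[LWX] C. Li, X. Wang, C. Xu, Algebraicity of the metric tangent cones and equivariant K-stability, J. Amer. Math. Soc. 34 (2021).

[LZ] J. Liu, X. Zhang, The conical Kähler-Ricci flow on Fano manifolds, arXiv:1402.1832.

[P1] D. H. Phong, J. Song, J. Sturm, X. Wang, The Ricci flow on the sphere with marked points, J. Differential Geom. 114 (2020).

[P2] D. H. Phong, J. Song, J. Sturm, X. Wang, Convergence of the conical Ricci flow on $S^2$ to a soliton, preprint (2015).

[R] Y. Rubinstein, Some discretizations of geometric evolution equations and the Ricci iteration on the space of Kähler metrics, Adv. Math. 218 (2008).

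[ST] N. Sesum, G. Tian, Bounding scalar curvature and diameter along the Kähler Ricci flow (after Perelman), J. Inst. Math. Jussieu 7 (2008).

[TZ] G. Tian, Z. Zhang, Regularity of Kähler-Ricci flows on Fano manifolds, Acta Math. 216 (2016).

[WZ] F. Wang, X. Zhu, Tian's partial $C^0$-estimate implies Hamilton-Tian's conjecture, Adv. Math. 381 (2021).

[Z] K. Zhang, Some refinements of the partial $C^0$ estimate, arXiv:1911.11328.
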